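\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{On the volume of the intersection of two convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $K$ and $L$ be origin-symmetric convex bodies in $\R^n$. What proportion of $K$ lies outside $tL$? Schechtman and Zinn [SZ] answered this question of Milman for the $L_p^n$ and $L_q^n$ balls, $p<q$. For that pair, the threshold value of $t$ was then found in [SS] and the exact exponent in [KPT]. All three papers use a representation by independent variables, which a general body does not have.

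Let $X$ be uniform in $K$, or more generally log-concave, and let $\|\cdot\|$ be the norm of $L$. Extending results of Paouris [P] and of Lata{\l}a and Strzelecka [LS], Zhang [Z] recently proved that
$$(\E\|X\|^h)^{1/h}\le \E\|X\|+C\sup_{u\in L^\circ}(\E|\ip uX|^h)^{1/h},\qquad h\ge1 .$$
This locates, up to a constant factor, the dilation that leaves out the proportion $e^{-h}$. Here we work up to a factor $1\pm\eps$, and on both sides of the threshold.

The main result, Theorem 4, says that at this precision the dimension plays no role. Outside a set of probability $e^{-h}$, {\sl every norm of every log-concave vector} agrees, to within $\eps$ times its mean, with a maximum of $\exp(Ch/\eps^2)$ affine functions. This number is optimal. It follows (Corollary 5) that for any $K$ and $L$ there is a polyhedron with $\exp(Ch/\eps^2)$ facets which lies between $(1-\eps)L$ and $(1+\eps)L$ on all but the proportion $e^{-h}$ of $K$. It also follows (Corollary 6) that the volume of $K\cap tL$ has a sharp threshold unless a single linear functional prevents it.

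In Section 4 we compute the dilation itself (Theorem 7). In particular (Corollary 8), we solve Milman's problem asymptotically for an {\sl arbitrary} isotropic body $K$ and the $L_q^n$ ball, $1<q<\infty$, whenever $h\to\infty$ and $h=o(n/\log^qn)$. The answer depends only on the Cram\'er transform of $X$ and on the means $\E\|X+b\|$.

Section 2 contains the tools. Lemma 1 is Zhang's interpolation and resampling argument [Z, Proposition 2.2], put in Lagrangian form and used in both directions. What we add to it is the two-sided estimate of Lemma 2, the fixed point construction of Lemma 3, and the arguments of Section 4. The sampling step in Theorem 4 is a form of the Poisson representation of Li and El Gamal [LE]. For Gaussian vectors, approximation by boundedly many affine functions was discovered by De, Nadimpalli, O'Donnell and Servedio [DNOS], with a bound doubly exponential in $1/\eps$. Corollary 6 is modelled on Friedgut's criterion [F], and Theorem 7 on the mean field approximations of Chatterjee and Dembo [CD].

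\section{Preliminaries}

Throughout, $X$ is a random vector in $\R^n$ with a log-concave density, $\mu$ is its law, and $C,c$ are positive universal constants. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. For a probability measure $\nu$, let $b_\nu$ be its barycenter and put $D(\nu)=\int\log(d\nu/d\mu)\,d\nu$. We call $\nu$ {\sl admissible} if $d\nu/d\mu$ is bounded. If $Y$ has law $\nu$ and $A$ takes finitely many values, then
\begin{equation}\label{chain}
\E\, D(\mathrm{law}(Y|A))=D(\nu)+I(A;Y).
\end{equation}
We use three classical facts.
\begin{itemize}
\item[(a)] If $(Y_0,Y_1)$ is the optimal quadratic coupling of admissible $\nu_0,\nu_1$, then for $0<\theta<1$ the law $\nu_\theta$ of $(1-\theta)Y_0+\theta Y_1$ satisfies $D(\nu_\theta)\le(1-\theta)D(\nu_0)+\theta D(\nu_1)$. See [AGS, Section 9.4].
\item[(b)] For every norm, $t>0$ and $r\ge1$, we have $P(\|X\|>rt)\le P(\|X\|>t)^{(r+1)/2}$. See [G]. In particular $\E\|X\|^2\le C(\E\|X\|)^2$.
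\item[(c)] A centered log-concave real variable $Z$ of variance one satisfies $P(Z\ge0)\ge1/e$ and $P(|Z|>x)\le e^{1-x}$. See [LV, Section 5].
\end{itemize}

Fix a finite set $U\subset\R^n$. Put $f(x)=\max_{u\in U}\ip ux$ and let $u(x)$ be the first maximizer in some fixed order. Fix a positive number $w\ge\E f(X-\E X)$. For an admissible $\nu$, a probability $\rho$ on $U$ and $s\ge0$, define
$$\Phi(s;\nu,\rho)=\max\{\E\ip AY-s\,I(A;Y):\ A\sim\rho,\ Y\sim\nu\},$$
$$\Delta(s;\nu,\rho)=\Phi(0;\nu,\rho)-\Phi(s;\nu,\rho).$$
The maximum is attained, by weak compactness of the set of couplings and lower semicontinuity of $I$. Let $I(s;\nu,\rho)$ be the information of any maximizing pair. We omit $\rho$ when it is fixed.

The function $\Phi(\cdot\,;\nu)$ is convex and Lipschitz, and $-I(s;\nu)$ is a subgradient at $s$. Hence $\Delta(s;\nu)=\int_0^sI(r;\nu)\,dr$. An independent pair shows that
\begin{equation}\label{indep}
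\Phi(s;\nu,\rho)\ge\ip{\bar u}{b_\nu},
\end{equation}
where $\bar u$ denotes the barycenter of $\rho$. Since $\E\ip A{X-\E X}\le w$ for every coupling, it follows that
\begin{equation}\label{width}
\Delta(s;\mu)\le w\qquad\text{and}\qquad s\,I(s;\mu)\le w .
\end{equation}

\begin{lemma}
Let $\nu$ be admissible and $D=D(\nu)$. For every $\rho$ and all $s,\eta>0$,
$$I((1+\eta)s;\nu)\le I(s;\mu)+\frac D\eta\qquad\text{and}\qquad I((1+\eta)s;\mu)\le I(s;\nu)+\frac{(1+\eta)D}\eta .$$
\end{lemma}

\begin{proof}
Put $s_0=s$ and $s_1=(1+\eta)s$. For $j=0,1$ let $\nu_j$ be admissible, let $D_j=D(\nu_j)$, and let $(A_j,Y_j)$ be a maximizer for $\Phi(s_j;\nu_j)$, with information $I_j$. Realize both pairs with the same $A=A_0=A_1$, coupling the conditional laws of $Y_0$ and $Y_1$ given $A$ optimally. Put $Z=(1-\theta)Y_0+\theta Y_1$. By (a) and \eqref{chain},
$$I(A;Z)\le\kappa:=(1-\theta)(I_0+D_0)+\theta(I_1+D_1).$$
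Draw $A'$ from the conditional law of $A$ given $Z$, independently of $(Y_0,Y_1)$ given $Z$. Then $A'\sim\rho$, $\E\ip{A'}Z=\E\ip AZ$, and $I(A';Y_j)\le I(A';Z)\le\kappa$. By maximality,
$$\E\ip{A'}{Y_j}-s_j\kappa\le\E\ip A{Y_j}-s_jI_j,\qquad j=0,1.$$
Add these with weights $1-\theta$ and $\theta$. The scalar products cancel, and what remains is
$$\theta(1-\theta)(s_1-s_0)(I_1-I_0)\le\big((1-\theta)D_0+\theta D_1\big)\big((1-\theta)s_0+\theta s_1\big).$$
For the first claim take $(\nu_0,\nu_1)=(\mu,\nu)$, divide by $\theta$ and let $\theta\to0$. For the second take $(\nu_0,\nu_1)=(\nu,\mu)$, divide by $1-\theta$ and let $\theta\to1$.
\end{proof}

\begin{lemma}
Let $\nu$ be admissible and $D=D(\nu)$. For every $\rho$ and $s>0$,
$$|\Delta(s;\nu)-\Delta(s;\mu)|\le2\sqrt{swD}\qquad\text{and}\qquad I(s;\nu)\le\frac{2w}s+D .$$
\end{lemma}

\begin{proof}
Integrate the two inequalities of Lemma 1 and use that $\Delta$ is nondecreasing in $s$:
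$$\Delta(s;\nu)\le(1+\eta)\Delta(s;\mu)+\frac{sD}\eta,\qquad \Delta(s;\mu)\le(1+\eta)\Big(\Delta(s;\nu)+\frac{sD}\eta\Big).$$
By \eqref{width}, $|\Delta(s;\nu)-\Delta(s;\mu)|\le\eta w+sD/\eta$. Now optimize in $\eta$. The second claim follows from Lemma 1 with $\eta=1$ and from \eqref{width}.
\end{proof}

Next we replace the maximum $f$ by a soft maximum. For $s>0$ and $a\in\R^U$ put
$$F_a(x)=s\log\sum_{u\in U}e^{(\ip ux+a_u)/s},\qquad \pi_x(u)=e^{(\ip ux+a_u-F_a(x))/s}.$$
For every probability $\sigma$ on $U$ we have $F_a(x)\ge\sum_u\sigma(u)(\ip ux+a_u)+sH(\sigma)$, with equality for $\sigma=\pi_x$. Apply this to the conditional law of $A$ given $Y=x$. For all admissible $\nu$ and all $\rho$ we get
\begin{equation}\label{gibbs}
\int F_a\,d\nu\ \ge\ \Phi(s;\nu,\rho)+\sum_u\rho(u)a_u+sH(\rho).
\end{equation}
If $\rho=\int\pi_x\,d\nu(x)$, then equality holds. In that case the pair in which $A$ has conditional law $\pi_Y$ is a maximizer for $\Phi(s;\nu,\rho)$.

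\begin{lemma}
Suppose that $\mu$ has compact support and that $P(u(X)=u)>0$ for every $u\in U$. For all $s,\lambda>0$ there is $a\in\R^U$ such that $g=f-F_a$ satisfies
$$\E e^{\lambda g(X)}\le e^{2\lambda^2sw}\qquad\text{and}\qquad \E e^{-\lambda g(X)}\le e^{2\lambda^2sw}.$$
\end{lemma}

\begin{proof}
For $a\in\R^U$ let $g=f-F_a$ and $Z_\pm=\E e^{\pm\lambda g(X)}$, and let $d\nu_\pm=e^{\pm\lambda g}d\mu/Z_\pm$. Define two probabilities on $U$ by
$$\alpha_u(a)=\nu_+\{x:u(x)=u\},\qquad \beta_u(a)=\int\pi_x(u)\,d\nu_-(x).$$
We first find $a$ with $\alpha(a)=\beta(a)$. Consider the continuous map
$$\Psi(a)_u=a_u+s\log\frac{\alpha_u(a)}{\beta_u(a)}=s\log\alpha_u(a)-s\log\int e^{(\ip ux-F_a(x))/s}\,d\nu_-(x).$$
The Lipschitz constant of $g$ is bounded independently of $a$, and hence so is its oscillation on the support of $\mu$. Therefore $\alpha_u(a)$ is bounded away from zero. The last integrals for two different values of $u$ have bounded ratio. So all the differences $\Psi(a)_u-\Psi(a)_v$ are bounded independently of $a$.

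Compose $\Psi$ with the orthogonal projection onto the hyperplane $\sum a_u=0$. This maps the hyperplane into a bounded subset of itself, so by Brouwer's theorem there is a fixed point. At that point $\alpha$ and $\beta$ are proportional, hence equal. Call their common value $\rho$. Adding a constant to all the $a_u$ changes neither $\nu_\pm$ nor $\pi_x$, so we may assume that $\E g(X)=0$. Then $Z_\pm\ge1$.

Since $u(\cdot)$ has law $\rho$ under $\nu_+$, we have $\int f\,d\nu_+\le\Phi(0;\nu_+,\rho)$. Trivially $\int f\,d\nu_-\ge\Phi(0;\nu_-,\rho)$. Use \eqref{gibbs} as an inequality for $\nu_+$ and as an equality for $\nu_-$. The terms depending only on $\rho$ and $a$ cancel. With $D_\pm=D(\nu_\pm)$, Lemma 2 gives
$$\int g\,d\nu_+-\int g\,d\nu_-\le\Delta(s;\nu_+,\rho)-\Delta(s;\nu_-,\rho)\le2\sqrt{swD_+}+2\sqrt{swD_-}.$$
On the other hand $\pm\lambda\int g\,d\nu_\pm=D_\pm+\log Z_\pm$. Hence
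$$\log Z_++\log Z_-\le\sum_\pm\big(2\lambda\sqrt{swD_\pm}-D_\pm\big)\le2\lambda^2sw .$$
Both logarithms are nonnegative, and the lemma follows.
\end{proof}

\section{The main result}

\begin{theorem}
Let $X$ be a log-concave random vector in $\R^n$ and let $\|\cdot\|$ be a norm. For all $0<\eps<1$ and $h\ge1$ there are $J\le\exp(Ch/\eps^2)$ functionals $u_1,\dots,u_J$ in the dual unit ball, and real numbers $c_1,\dots,c_J$, such that
$$P\Big(\Big|\,\|X\|-\max_{j\le J}\big(\ip{u_j}X+c_j\big)\Big|>\eps\,\E\|X-\E X\|\Big)\le e^{-h}.$$
Here $C$ is a universal constant.
\end{theorem}

\begin{proof}
Put $k=h+2$. We work first in the setting of Section 2, with $\mu$ compactly supported. We shall find a maximum $G$ of at most $\exp(Ch/\eps^2)$ affine functions, with linear parts in $U$, such that
\begin{equation}\label{goal}
P(|f(X)-G(X)|>\eps w)\le5e^{-k}.
\end{equation}
Discard those $u$ for which $P(u(X)=u)=0$. Apply Lemma 3 with
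$$s=\frac{\eps^2w}{32k},\qquad\lambda=\sqrt{\frac k{2sw}},$$
and write $F=F_a$. Then $2\lambda^2sw=k$ and $\lambda\eps w/2=2k$, so
\begin{equation}\label{first}
P(|f(X)-F(X)|>\eps w/2)\le2e^{-k}.
\end{equation}

We next show that $\pi_x$ is usually not too far from its average $\pi=\E\pi_X$. Put
$$r_x(u)=\frac{\pi_x(u)}{\pi(u)},\qquad i(x)=\sum_u\pi_x(u)\log r_x(u),\qquad d=\frac{2w}s+2k,\qquad B=\{x:i(x)>d\}.$$
Suppose that $\mu(B)>0$. Let $\nu$ be $\mu$ conditioned on $B$, so that $D=D(\nu)=\log(1/\mu(B))$, and let $\rho=\int\pi_x\,d\nu$. The pair with $Y\sim\nu$ and $A\sim\pi_Y$ is a maximizer for $\Phi(s;\nu,\rho)$. The entropy of $\rho$ relative to $\pi$ is at most $D$, since these are the images of $\nu$ and $\mu$ under the same kernel. By Lemma 2,
$$d<\int i\,d\nu=I(A;Y)+\sum_u\rho(u)\log\frac{\rho(u)}{\pi(u)}\le\frac{2w}s+2D .$$
Thus $D>k$, and in all cases
\begin{equation}\label{second}
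\mu(B)\le e^{-k}.
\end{equation}

Now we sample. Put $y=1/(2k+2)$ and $J=\lceil e^{2d+2}/y\rceil$. Since $d\le66k/\eps^2$, we have $J\le\exp(Ch/\eps^2)$. Let $u_1,\dots,u_J$ be independent with law $\pi$, and define
$$G(x)=\max_{j\le J}\Big(\ip{u_j}x+a_{u_j}-s\log\big(j\,\pi(u_j)\big)\Big).$$
Then $G(x)=F(x)+s\log M(x)$, where $M(x)=\max_jr_x(u_j)/j$.

Fix $x\notin B$. Since $r_x$ has mean one under $\pi$,
$$P(M(x)>e^k)\le\sum_{j\ge1}\pi(r_x>je^k)\le e^{-k}.$$
For the other direction, $r\log(1/r)\le1$ shows that the positive part of $\log r_x$ has mean at most $d+1$ under $\pi_x$. Hence $\pi_x(r_x\le Jy)\ge1/2$. For $r\le Jy$, at least $r/y-1$ indices $j\le J$ satisfy $jy\le r$. Therefore
$$P(M(x)<y)\le\exp\Big(-\sum_{j\le J}\pi(r_x\ge jy)\Big)\le\exp\Big(1-\frac{\pi_x(r_x\le Jy)}y\Big)\le e^{-k}.$$
As $\log(1/y)\le2k$, with probability at least $1-2e^{-k}$ we have $|G(x)-F(x)|\le2sk\le\eps w/2$. By Fubini's theorem there is a sample for which
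$$\mu\{x\notin B:|G(x)-F(x)|>\eps w/2\}\le2e^{-k}.$$
Together with \eqref{first} and \eqref{second} this proves \eqref{goal}.

In the general case put $w_0=\E\|X-\E X\|$. Let $X'$ be $X$ conditioned on a Euclidean ball, so large that its complement has probability at most $e^{-h}/4$ and $\E\|X'-\E X'\|\le2w_0$. Choose a finite subset $U$ of the dual unit ball such that $|\,\|x\|-f(x)|\le\eps w_0$ on that ball. Apply \eqref{goal} to $X'$ with $w=2w_0$. Since $5e^{-2}+1/4<1$, we get the theorem with $3\eps$ in place of $\eps$, which is enough.
\end{proof}

\noindent{\bf Remarks.}

1. The bound on $J$ is optimal, apart from the value of $C$, for all $h$ larger than a universal constant. Let $X$ be standard Gaussian in $\R^n$, with the Euclidean norm. Then $P(|X|\le\sqrt n)\ge1/2$ and $P(|X|\ge\sqrt n+c\sqrt h)\ge4e^{-h}$. Take $n$ to be the largest integer with $4\eps\sqrt n\le c\sqrt h$, and let $G$ be any function as in the theorem. There are radii $r_0\le\sqrt n$ and $r_1\ge\sqrt n+c\sqrt h$ such that $G$ is within $\eps\sqrt n$ of the norm on three quarters of each of the two spheres. So $G(r_1\xi)-G(r_0\xi)\ge(r_1-r_0)/2$ for half of all unit vectors $\xi$. Each such $\xi$ lies in a cap $\{\ip{u_j}\xi\ge1/2\}$, and such a cap has measure at most $e^{-n/8}$. Hence $J\ge e^{n/8}/2$, and $n$ is of order $h/\eps^2$.

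2. The proof did not use the symmetry of the norm. It applies to the support function of any compact set.

3. The error is measured against the mean of the norm. The conjecture of Lata{\l}a and Wojtaszczyk [LW] concerns the finer scale of the fluctuations, and we do not prove it.

\medskip
Here is the geometric form of the theorem. Nothing is assumed about the size or the position of $L$. For $\mu$ uniform on $K$ it is the statement announced in the introduction.

\begin{corollary}
Let $\mu$ be a log-concave probability measure and $L$ an origin-symmetric convex body in $\R^n$. For all $0<\eps<1/2$ and $h\ge1$ there is an intersection $Q$ of at most $\exp(Ch/\eps^2)$ half-spaces such that
$$\mu\big((1-\eps)L\setminus Q\big)+\mu\big(Q\setminus(1+\eps)L\big)\le e^{-h}.$$
\end{corollary}

\begin{proof}
If $\mu(2L)=0$, take $Q$ empty. Otherwise put $\eta=e^{-h-3}$ and apply Theorem 4 to $\mu$ conditioned on $2L$, for which $\E\|X-\E X\|\le4$. We get a maximum $G$ of $\exp(Ch/\eps^2)$ affine functions such that $|\,\|x\|-G(x)|\le\eps$ on $2L$, outside a set of $\mu$-measure at most $\eta$. Put $Q=\{G\le1\}$. Then
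$$\mu\big((1-\eps)L\setminus Q\big)+\mu\big(Q\cap(2L\setminus(1+\eps)L)\big)\le\eta .$$
We may assume that $\mu(Q)>0$. Let $\alpha=\mu(Q\setminus\frac32L)/\mu(Q)$. By (b), applied to $\mu$ conditioned on $Q$,
$$\eta\ge\mu\big(Q\cap(2L\setminus\tfrac32L)\big)\ge\mu(Q)(\alpha-\alpha^{7/6})\ge\mu(Q)\,\alpha(1-\alpha)/6 .$$
If $\alpha\le1/2$, then $\mu(Q\setminus\frac32L)\le12\eta$, and $Q$ works because $13\eta\le e^{-h}$. If $\alpha>1/2$, then $\mu(Q\cap\frac32L)\le12\eta$. In that case $\mu((1-\eps)L)\le13\eta$, and the empty set works.
\end{proof}

A sequence of pairs $K,L$ has a sharp threshold if $\|X\|/\E\|X\|\to1$ in probability. This clearly fails if the average of the norm over the sections of $K$ parallel to some hyperplane varies substantially with the section. The next corollary shows that there is no other obstruction.

\begin{corollary}
For every $\eps>0$ there is $\delta>0$, independent of the dimension, with the following property. Let $X$ be log-concave, let $\|\cdot\|$ be a norm, and put $m=\E\|X\|$. If $\E|\,\|X\|-m|\ge\eps m$, then there is $\theta\in\R^n$ such that
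$$\E\,\big|\,\E\big(\|X\|\ \big|\ \ip\theta X\big)-m\big|\ge\delta m .$$
\end{corollary}

\begin{proof}
Suppose not. Then there are vectors $X_l$ and norms such that $Z_l=\|X_l\|$ has mean one, $\E|Z_l-1|\ge\eps$, and
$$\sup_\theta\big|\E(Z_l-1)e^{i\ip\theta{X_l}}\big|\to0 .$$
By (b), the $Z_l$ are bounded in $L_2$. Apply Theorem 4 and truncate the resulting maximum. We get numbers $J$ and $R$ independent of $l$, linear images $V_l\in\R^J$ of $X_l$, and functions $G_l:\R^J\to[0,R]$, such that $\E|Z_l-G_l(V_l)|\le\eps/3$. The coordinates of $V_l$ have first absolute moment at most one, and $G_l$ is $1$-Lipschitz in the supremum norm.

Along a subsequence, $(Z_l,V_l)\to(Z,V)$ in law and $G_l\to G$ locally uniformly. Then $\E|Z-1|\ge\eps$ and $\E|Z-G(V)|\le\eps/3$. Also $\E(Z-1)e^{i\ip aV}=0$ for all $a\in\R^J$, which means that $\E(Z|V)=1$. Hence $\E|1-G(V)|\le\eps/3$, so $\E|Z-1|\le2\eps/3$. This is a contradiction.
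\end{proof}

\section{The volume that is left}

From now on $\E X=0$ and $m=\E\|X\|$. Define $t_h$ by $P(\|X\|>t_h)=e^{-h}$, and put
$$\Lambda^*(b)=\sup_\theta\big(\ip\theta b-\log\E e^{\ip\theta X}\big),\qquad B_h=\{\Lambda^*\le h\},\qquad\tau_h=\max_{b\in B_h}\E\|X+b\| .$$
The set $B_h$ is compact and convex and contains $0$, so $\tau_h\ge m$. By the variational formula for entropy, $\Lambda^*(b_\nu)\le D(\nu)$. For $a\ge1$ we have $B_{ah}\subset aB_h$ and, by Jensen's inequality, $\E\|X+ab\|\le a\E\|X+b\|$. Hence $\tau_{ah}\le a\tau_h$.

The next theorem says that $t_h$ is the largest mean that a translation of cost $h$ can produce, provided that $e^{O(h)}$ functionals see only a small part of $m$.

\begin{theorem}
Let $\|\cdot\|$ be a uniformly convex norm. For every $\eps>0$ there is $\delta>0$, depending only on $\eps$ and on a lower bound for the modulus of convexity, with the following property. Let $X$ be centered and log-concave, let $h\ge1/\delta$, and assume that
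\begin{equation}\label{hyp}
\E\max_{u\in S}|\ip uX|\le\delta m\quad\text{for every subset $S$ of the dual unit ball with }|S|\le e^{h/\delta}.
\end{equation}
Then $(1-\eps)\tau_h\le t_h\le(1+\eps)\tau_h$.
\end{theorem}

\begin{proof}
It is enough to get an error $C\eps$ for small $\eps$. We take $\delta$ as small as the argument requires, and put $\gamma=\delta^{1/4}$ and $s=\gamma m/h$. Choose a finite subset $U$ of the dual unit ball with $f(x)\ge(1-\delta)\|x\|$ for all $x$, and take $w=m$. We write $t=t_h$ and $\tau=\tau_h$.

We begin by showing that, for every $\rho$,
\begin{equation}\label{low}
\Phi(s;\mu,\rho)\le C\gamma^2m\qquad\text{and}\qquad I(2s;\mu,\rho)\le C\gamma h .
\end{equation}
Put $F(x)=s\log\sum_u\rho(u)e^{\ip ux/s}$. By \eqref{gibbs}, $\Phi(s;\mu,\rho)\le\E F(X)$. Let $k=\gamma^{-2}$, and let $x$ satisfy $\|x\|\le km$ and $F(x)\ge0$. The $u$ with $\ip ux<F(x)-s$ contribute at most half of the sum defining $F(x)$, and every $u$ has $\ip ux\le km$. So the remaining $u$ have $\rho$-measure at least $e^{-km/s}/2$.

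A sample $S$ of $\lceil2ke^{km/s}\rceil\le e^{h/\delta}$ independent points from $\rho$ therefore contains one of them with probability at least $1-e^{-k}$. Since $F\le\|\cdot\|$, we get from \eqref{hyp} and (b)
$$\E F(X)\le\delta m+s+e^{-k}m+\E\|X\|\mathbf 1_{\{\|X\|>km\}}\le C\gamma^2m .$$
A maximizer for $\Phi(2s;\mu,\rho)$ has $\E\ip AX\ge2sI(A;X)$, by \eqref{indep}. Hence $sI(2s;\mu,\rho)\le\Phi(s;\mu,\rho)$. This proves \eqref{low}.

\medskip
We turn to the upper bound. By (b), the shell $\Sigma=\{t<\|x\|\le2t\}$ has measure at least $e^{-h}/2$. Put $\beta=\sqrt\gamma$. Among the admissible measures carried by $\Sigma$, choose $\nu$ to maximize
$$\mathcal J(\nu)=\frac{\|b_\nu\|^2}{t^2}-\frac{D(\nu)}{\beta h}$$
to within $\beta$. Comparison with $\mu$ conditioned on $\Sigma$ gives $D(\nu)\le(1+6\beta)h\le2h$.

Let $\rho$ be the law of $u(\cdot)$ under $\nu$, and put $s_1=m/h$. By Lemma 1 and \eqref{low},
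$$I(r;\nu,\rho)\le I(2s;\mu,\rho)+\frac{2sD(\nu)}{r-2s}\le C\gamma h+\frac{8sh}r\qquad\text{for }r\ge4s .$$
In particular $I(s_1;\nu,\rho)\le C\gamma h$. Integrate from $4s$ to $s_1$, and apply Lemma 2 at $4s$. Since $\Phi(4s;\mu,\rho)\ge0$, we get
\begin{equation}\label{up1}
\Delta(s_1;\nu,\rho)\le\Delta(4s;\mu,\rho)+C\sqrt\gamma\,m\le\Phi(0;\mu,\rho)+C\beta m .
\end{equation}

Let $(A,Y)$ be a maximizer for $\Phi(s_1;\nu,\rho)$, and put $b=b_\nu$ and $b_A=\E(Y|A)$. The conditional laws of $Y$ given $A$ are admissible and are carried by $\Sigma$. By the choice of $\nu$ and \eqref{chain},
$$\E\|b_A\|^2-\|b\|^2\le t^2\Big(\frac{I(A;Y)}{\beta h}+\beta\Big)\le C\beta t^2 .$$
The square of the norm is uniformly convex on bounded sets. So there is $\omega>0$, depending only on $\eps$ and the modulus, such that
$$\tfrac12\|x\|^2+\tfrac12\|y\|^2-\big\|\tfrac12(x+y)\big\|^2\ge\omega t^2\quad\text{whenever }\|x\|,\|y\|\le2t\text{ and }\|x-y\|\ge\eps t .$$
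Apply this to $b_A$ and $b$, and note that $\E\|\frac12(b_A+b)\|^2\ge\|b\|^2$. We get $P(\|b_A-b\|\ge\eps t)\le C\beta/\omega$, so $\E\|b_A-b\|\le2\eps t$ if $\delta$ is small. Consequently
\begin{equation}\label{up2}
\Phi(s_1;\nu,\rho)\le\E\ip A{b_A}\le\ip{\bar u}b+2\eps t .
\end{equation}
Now $\ip{\bar u}b+\Phi(0;\mu,\rho)\le\E\|X+b\|\le(1+6\beta)\tau$, because $\Lambda^*(b)\le D(\nu)$. Adding \eqref{up1} and \eqref{up2},
$$(1-\delta)t\le\int f\,d\nu\le\Phi(0;\nu,\rho)\le(1+6\beta)\tau+2\eps t+C\beta m .$$
Thus $t\le(1+C\eps)\tau$.

\medskip
For the lower bound, choose $b\in B_h$ with $\E\|X+b\|=\tau$. Let $\rho$ be the law of $u(X+b)$, and put $z=\ip{\bar u}b$. Then $z\le\|b\|\le\tau$ and $(1-\delta)\tau\le z+\Phi(0;\mu,\rho)$. We claim that $Z=\ip{\bar u}X$ satisfies
\begin{equation}\label{cap}
P(Z\ge(1-\eps)z)\ge2e^{-h}.
\end{equation}
For $z\le0$ this follows from (c). Let $z>0$ and $x_0=(1-\eps)z$. The Cram\'er transform of $Z$ at $z$ is at most $\Lambda^*(b)\le h$, so $P(Z\ge x_0)=e^{-a}$ with $a$ finite. Suppose that $a>h-1$.

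The function $-\log P(Z\ge x)$ is convex and is at most $1$ at $0$. So its slope $\kappa$ at $x_0$ is at least $(a-1)/x_0$, and $P(Z\ge x)\le e^{-a-\kappa(x-x_0)}$ for all $x$. In other words, $Z$ is stochastically dominated by $x_0+(\mathcal E-a)/\kappa$, where $\mathcal E$ is a standard exponential variable. Comparing Cram\'er transforms at $z$ gives
$$h\ge y-1-\log y,\qquad\text{where }y=a+\kappa(z-x_0)\ge(1+\eps)(h-2)+1 .$$
This forces $\eps h\le4+\log(2h)$, which is false for $h\ge1/\delta$ and small $\delta$. So $a\le h-1$, and \eqref{cap} holds.

Let $\nu$ be $\mu$ conditioned on the event $\{Z\ge(1-\eps)z,\ \|X\|\le t\}$. By \eqref{cap}, $D(\nu)\le h$. Using \eqref{indep}, Lemma 2 and \eqref{low} in turn,
\begin{align*}
t\ \ge\ \Phi(0;\nu,\rho)&=\Phi(s;\nu,\rho)+\Delta(s;\nu,\rho)\\
&\ge(1-\eps)z+\Phi(0;\mu,\rho)-C\gamma^2m-2\sqrt\gamma\,m\ \ge\ (1-C\eps)\tau.\qedhere
\end{align*}
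\end{proof}

Recall that $X$ is isotropic if it is centered and has identity covariance. We write $\|\cdot\|_q$ for the $\ell_q^n$ norm and $|\cdot|$ for the Euclidean norm.

\begin{corollary}
Fix $1<q<\infty$. Let $X$ be any isotropic log-concave vector in $\R^n$, and let $h\to\infty$ with $h=o(n/\log^qn)$. Then, uniformly in $X$, the number $t_h$ defined by $P(\|X\|_q>t_h)=e^{-h}$ satisfies
$$t_h=(1+o(1))\max_{\Lambda^*(b)\le h}\E\|X+b\|_q .$$
For $q=2$ this reads $t_h^2=(1+o(1))\big(n+\max_{\Lambda^*(b)\le h}|b|^2\big)$. In particular, for every fixed $t>1$,
$$P(|X|>t\sqrt n)\le\exp\Big(-(1-o(1))\sqrt{(t^2-1)\,n}\Big),$$
and the exponent is attained when the coordinates are independent centered exponential variables.
\end{corollary}

\begin{proof}
The spaces $\ell_q^n$ are uniformly convex, uniformly in $n$, and $m\ge cn^{1/q}$. So we only have to check \eqref{hyp} for each fixed $\delta$.

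Let $\Gamma$ be a standard Gaussian vector. Eldan and Lehec [EL] proved that $\E N(X)\le C\kappa_n\sqrt{\log n}\,\E N(\Gamma)$ for every seminorm $N$. Here $\kappa_n$ is the supremum of the Hilbert--Schmidt norm of $\E\ip X\theta X\otimes X$ over unit vectors $\theta$ and isotropic log-concave $X$. It is now known that $\kappa_n\le2\sqrt2$; see [KL].

Let $k=\lceil h/\delta\rceil$, and let $S$ be a set of at most $e^k$ points in the dual unit ball. If $q\le2$, every $u\in S$ has $|u|\le n^{1/q-1/2}$, so $\E\max_S|\ip u\Gamma|\le Cn^{1/q}\sqrt{k/n}$. If $q>2$, write $u=u'+u''$, where $u'$ consists of the $k$ largest coordinates. Then $|\ip{u'}\Gamma|\le k^{1/q}\|\Gamma\|_\infty$ and $|u''|\le k^{1/q-1/2}$, so $\E\max_S|\ip u\Gamma|\le Ck^{1/q}\sqrt{\log n}$. In both cases the bound is $o(n^{1/q}/\sqrt{\log n})$. This proves \eqref{hyp}, and with it the first claim.

For $q=2$, the thin shell bound $\mathrm{Var}\,|X|^2\le8n$ (see [KL]) shows that $|X+b|^2-n-|b|^2$ has $L_2$ norm $O(\sqrt n+|b|)$. So $\E|X+b|=(1+o(1))\sqrt{n+|b|^2}$, uniformly in $b$.

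By (c), for each $0<\lambda<1$ the expectation $\E e^{\lambda\ip\theta X}$ is bounded, uniformly in $X$ and in the unit vector $\theta$. Hence $\max_{B_h}|b|\le(1+o(1))h$. Equality holds for exponential coordinates, as then $\Lambda^*(xe_1)=x-\log(1+x)$. Taking $h=\kappa\sqrt n$, with $\kappa$ just below or just above $\sqrt{t^2-1}$, gives the last two claims.
\end{proof}

\noindent{\bf Remarks.}

1. Some assumption like \eqref{hyp} is needed. For the standard Gaussian vector, the Euclidean norm and $h=n$, we have $\tau_h^2\sim3n$ but $t_h^2>4n$ for large $n$. In that range it is cheaper to dilate $X$ than to translate it. Theorem 4 has no such restriction.

2. Uniform convexity was used only for \eqref{up2}, so the lower bound in Theorem 7 holds for all norms. We do not know whether the upper bound does.

\end{document}
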